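# Skein-valued curve counts for arbitrary Lagrangians, and their gluing formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct invariant counts of holomorphic curves of all genera with boundary on any closed, oriented Lagrangian in a closed symplectic 6-manifold. They take values in the worldsheet skein module, and need no hypothesis on the Maslov class or the first Chern class. We then define counts relative to a symplectic divisor and prove a gluing formula for symplectic sums, in which a contact of order $n$ has weight $-(q^{n/2}-q^{-n/2})^2/n$. The proofs rest on a perturbation that gives each local sheet of a curve its own almost complex structure. They use neither polyfolds nor Kuranishi structures.

## 1. Introduction

Let $(X,\omega)$ be a closed symplectic 6-manifold, and let $L\subset X$ be a closed, oriented Lagrangian submanifold with a Spin structure. A naive count of holomorphic curves with boundary on $L$ jumps whenever a boundary node forms. In genus zero, corrections for these jumps were found by Fukaya [Fu], Welschinger [We] and Solomon–Tukachinsky [ST]; see also Iacovino [Ia]. Ekholm and Shende recognised the jumps as skein relations, and defined invariants in all genera when $X$ is Calabi–Yau and $L$ has Maslov class 0 [ES1, ES2, ES3]. The natural target of these invariants is the worldsheet skein module of Ekholm, Longhi and Nakamura [ELN].

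Parker [P1] found the signs in this module for every oriented $L$, and made two predictions. The invariants should exist without the Calabi–Yau and Maslov hypotheses, and they should obey a gluing formula when $(X,L)$ degenerates. We prove the first prediction, and prove the second for degenerations into two pieces.

The closest earlier result is due to Shende and Zhang [SZ]. They give HOMFLYPT-valued and Conway-valued counts in a general 6-manifold when there is at least one boundary constraint, by running the polyfold arguments of [ES3]. Our first theorem needs no boundary constraint, takes values in the worldsheet module, and has a proof independent of [ES3]. We know of no earlier relative invariants or symplectic sum formula for skein-valued counts.

The main difficulty is to remove multiple covers by a perturbation that ignores boundary nodes and ghost components. We label the sheets of a curve in finitely many coordinate boxes away from $L$, and perturb $J$ on each sheet according to its label. The strength of the perturbation depends on the radius over which the sheet is a good graph. In a limit, this radius is either the expected one or the distance to a singular point of the limit. So every limit solves a Fredholm problem of the right index, and a dimension count excludes the singular ones.

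Several ingredients are borrowed. Multivalued perturbations go back to Fukaya–Ono [FO], and breaking symmetry by labelled intersections is an idea of Cieliebak–Mohnke [CM]. The exclusion of ghosts is the censorship principle of [ES2, DW], which we prove using Allard's theorem as in [DIW].

The gluing formula differs from the Gromov–Witten formula of [LR, IP]. Gluing two curves at a contact of order $n$ gives $n$ curves, as usual. However, the diagonal that matches the contact points is not a generic constraint: contact points can collide on both sides at once with no loss of dimension. Correcting for these collisions produces quantum integers, like those in tropical formulae for threefolds [P2].

We do not treat normal-crossing degenerations, or degenerations of $L$ itself. Nor do we compare our count with the polyfold count when multiple covers are present.

Section 2 recalls the skein modules and Parker's signs. Section 3 defines the perturbation, Section 4 describes limits of solutions, and Section 5 proves invariance. Section 6 constructs the relative invariants, and Section 7 proves the gluing formula.

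### 1.1. The invariance and gluing theorems

Write $\mu$ for the Maslov class and $\widehat{\mathrm{Sk}}(X,L)$ for the completed worldsheet skein module. Its refinement $\widehat{\mathrm{Sk}}{}^+(X,L)$ uses only worldsheets whose components have positive area (Section 2.2).

**Theorem 1.1 (Invariance).** *For $\beta\in H_2(X,L;\mathbb Z)$ and $k\ge0$, the count (3.2) defines a linear map*
$$Z_\beta\colon H_{4k-\mu(\beta)}\big((X\setminus L)^k;\mathbb Q\big)\longrightarrow \widehat{\mathrm{Sk}}{}^+(X,L)$$
*that is independent of the almost complex structure and the perturbation.*

1. *It is unchanged by deformations of $\omega$ that keep $L$ Lagrangian and fix $[\omega]\in H^2(X,L;\mathbb R)$. In particular, it is a Hamiltonian isotopy invariant of $L$.*
2. *Its image in $\widehat{\mathrm{Sk}}(X,L)$ is unchanged by all deformations of $\omega$ that keep $L$ Lagrangian.*

We extend our invariants by zero in other degrees. A 4-chain $C$ bounding $2L$ gives a map $\rho_C$ to the HOMFLYPT skein module of $L$, with variables $a$ and $z=q^{1/2}-q^{-1/2}$.

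**Theorem 1.2 (Relative invariants and gluing).**

1. *Let $V\subset X\setminus L$ be a closed symplectic submanifold of codimension 2, and let $\eta=(\eta_1,\dots,\eta_\ell)$ be positive integers with sum $V\cdot\beta$. Counting curves with contact orders $\eta$ along $V$ defines a linear map*
$$Z^{X/V}_{\beta,\eta}\colon H_{4k+2\ell-\mu(\beta)+2V\cdot\beta}\big((X\setminus(L\cup V))^k\times V^\ell;\mathbb Q\big)\longrightarrow\widehat{\mathrm{Sk}}{}^+(X,L)$$
*that is independent of the almost complex structure and the perturbation.*

2. *Let $(X,L)$ be the symplectic sum of $(X_1,L_1)$ and $(X_2,L_2)$ along $V$. Suppose that $C_i\subset X_i\setminus V$ is a bounding chain for $L_i$, and put $C=C_1+C_2$. Let $\alpha_i\in H_*((X_i\setminus(L_i\cup V))^{k_i};\mathbb Q)$ and $\beta_0\in H_2(X_1\cup_VX_2,L;\mathbb Z)$. Then*
$$\sum_{\beta\mapsto\beta_0}\rho_CZ_\beta(\alpha_1\times\alpha_2)=\sum_{\beta_1+\beta_2=\beta_0}\ \sum_{\ell,\eta}\frac1{\ell!}\prod_{j=1}^{\ell}\frac{-(q^{\eta_j/2}-q^{-\eta_j/2})^2}{\eta_j}\;\Big(\rho_{C_1}Z^{X_1/V}_{\beta_1,\eta}\otimes\rho_{C_2}Z^{X_2/V}_{\beta_2,\eta}\Big)(\alpha_1\times\Delta_\ell\times\alpha_2),$$
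*where $\Delta_\ell$ is the class of the diagonal in $V^\ell\times V^\ell$, expanded using the Künneth theorem.*

Each weight is a polynomial in $z^2$, and each sum is finite to any given order in $z$.

## 2. Worldsheet skein modules and wall orientations

In this section, we fix a class of almost complex structures and state what we need from [P1].

### 2.1. Adapted almost complex structures

Call an $\omega$-tame $J$ *adapted* if it is integrable on a neighbourhood $U$ of $L$, and $U$ has an anti-holomorphic involution with fixed locus $L$. Holomorphic curves then extend across their boundaries by reflection; we call this *doubling*. We take $\bar U$ inside a tubular neighbourhood of $L$. By Stokes' theorem, $\bar U$ contains no nonconstant compact curve with boundary on $L$.

**Lemma 2.1.** *Adapted structures exist. Let $\omega_t$ be a path of symplectic forms for which $L$ is Lagrangian, and let $J_0$ and $J_1$ be adapted to its ends. After pulling back by an isotopy of $(X,L)$, they are joined by a path of adapted structures that is constant near $L$.*

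*Proof.* A tame structure identifies $TX|_L$ with $TL\otimes\mathbb C$. Extend this to an identification of a neighbourhood of $L$ with a complexification of $L$. The resulting complex structure is tame near $L$, so it extends to a tame structure on $X$.

The structures $J_0,J_1$ give two real analytic structures on $L$. By Grauert's approximation theorem, there is an isotopy $\varphi_t$ of $L$ from the identity to an analytic diffeomorphism between them. Choose $\omega_t$-tame structures $I_t$ on $TX|_L$ joining $J_0$ to $J_1$. Extend $\varphi_t$ to an isotopy of $X$ whose derivative along $L$ takes $J_0$ to $I_t$. By uniqueness of tubular neighbourhoods, we may arrange that $\varphi_1$ is holomorphic near $L$. Then $\varphi_t^*\omega_t$ tames $J_0$ near $L$. The required path exists because the space of tame structures is contractible. ∎

### 2.2. Walls and skein relations

A *worldsheet* is a smooth embedding $u\colon(\Sigma,\partial\Sigma)\to(X,L)$ of a compact Riemann surface, such that $u^{-1}(L)=\partial\Sigma$ and $du$ is complex-linear along $\partial\Sigma$. Disconnected domains and closed components are allowed. A *wall curve* is an immersion $v$ that satisfies these conditions with exactly one exception, of one of two kinds.

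- *Hyperbolic:* two boundary points have the same image, and the boundary tangents there are independent. The wall is *connected* if the points lie on one boundary component, and *disconnected* otherwise.
- *Elliptic:* an interior point maps to $L$. There $dv$ is complex-linear, and its image meets $TL$ only in $0$.

Pushing $v$ off the wall gives worldsheets $v_\pm$ in the positive and negative chambers of [P1, §1.1]. Forming a boundary node at the exceptional point and smoothing it gives a worldsheet $u$ with $\chi(u)=\chi(v)-1$. The module $\mathrm{Sk}(X,L)$ is spanned over $\mathbb Q$ by isotopy classes of worldsheets, with the relations
$$[v_+]-[v_-]=\begin{cases}[u]&\text{at an elliptic or connected hyperbolic wall,}\\-[u]&\text{at a disconnected hyperbolic wall.}\end{cases}\tag{2.1}$$

Define $\mathrm{Sk}^+(X,L)$ by using only those generators and relations in which every component has positive area. Let $\mathcal F^m$ be the span of the worldsheets with $\chi\le-m$. A hat denotes completion with respect to this filtration. The modules for different $J$ are identified by isotopy, as in Lemma 2.1; this is canonical because the space of tame structures is contractible.

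### 2.3. Orientations and the HOMFLYPT homomorphism

Frame $L$ compatibly with its Spin structure. The framing orients the deformation complex of a bordered curve by the *holomorphic orientation* of [P1, Definition 4.5]. This is defined for any real Cauchy–Riemann operator on a rank 3 bundle pair, coupled to variations of the domain, and is continuous in families. It is compatible with interior nodes, disjoint unions and interior marked points, when the extra factors have their complex orientations [P1, Lemma 4.12, Remarks 4.13 and 4.14].

**Theorem 2.2** (Parker [P1, Theorem 1.2 and Remark 4.19])**.** *Orient a wall as the boundary of the family that smooths the corresponding node. At an elliptic or connected hyperbolic wall, this agrees with its orientation as the boundary of the negative chamber. At a disconnected hyperbolic wall, it agrees with its orientation as the boundary of the positive chamber.*

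Let $C$ be a bounding chain as in [P1, Assumption 2.4], so that $\partial C=2L$. By [P1, Lemma 2.5], the formula
$$\rho_C(u)=(-1)^{(3\chi(u)-b(u))/2}\,z^{-\chi(u)}\,a^{u\cdot C}\,\langle\partial u\rangle\tag{2.2}$$
defines a homomorphism to the HOMFLYPT skein module of $L$. Here $b(u)$ is the number of boundary components, and $\langle\partial u\rangle$ is the framed boundary link. We complete the target with respect to the submodules $z^m\Lambda$, where $\Lambda$ is the $\mathbb Q[a^{\pm1},z]$-span of framed links. Then $\rho_C$ extends to the completions.

## 3. Sheet perturbations

In this section, we define the perturbed equation and prove compactness.

Fix a bound $E$ and an integer $m$. Every curve will have area at most $E$, Euler characteristic $\chi>-m$, and no constant connected component. For a nodal curve, $\chi$ refers to its smoothing. We treat together a single adapted $J$ and a path $(\omega_t,J_t)$ with $J_t$ constant near $L$. The parameter space $T$ is a point or $[0,1]$, and we usually omit $t$.

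### 3.1. Boxes and sheets

Write $\mathbb D_r\subset\mathbb R^2$ for the open disc of radius $r$.

**Definition 3.1.** A *box* is an open embedding $b\colon\mathbb R^2\times\mathbb R^4\to X\setminus\bar U$. Write $\pi_b$ for the projection of its image to $\mathbb R^2$.

A *graph* of radius $r$ for a map $u$ is an open disc $S$ in the domain that $u$ maps diffeomorphically onto $\{b(x,g(x)):x\in\mathbb D_r\}$, for some function $g$. Its *size* is $e(S)=\|g\|^2_{H^3(\mathbb D_r)}$.

A *sheet* is a graph with
$$r>\tfrac14,\qquad r+e(S)=1,$$
that extends to a graph of larger radius.

**Lemma 3.2.**

1. *Distinct sheets in one box are disjoint. Their number is bounded in terms of the area of $u$.*
2. *If $u$ is an immersion, every graph with $r>1/4$ and $r+e\le1$ lies in a unique sheet.*
3. *A sheet persists under small deformations of $u$. For each $l$, its radius is a $C^l$ function of $u\in W^{n,p}$ once $n$ is large.*

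*Proof.* A graph is a connected component of $(\pi_b\circ u)^{-1}(\mathbb D_r)$. So two graphs that meet are nested, and $r+e$ increases strictly with $r$. This gives disjointness. Since $H^3\subset C^{1,\alpha}$, all sheets lie in a compact part of the box, and their areas are bounded below.

For (2), a graph of finite size is $C^1$ up to its boundary. As $u$ is an immersion, its parametrisation by $\mathbb D_r$ is Lipschitz, and extends to the closed disc. Along this closed disc, $\pi_b\circ u$ is injective and is a local diffeomorphism. So the graph extends. It follows that $r+e$ is unbounded on the maximal extension, and takes the value 1 exactly once.

For (3), apply the implicit function theorem, using $\partial_r(r+e)\ge1$. ∎

### 3.2. The perturbed equation

Fix a smooth function $w\colon\mathbb R\to[0,1]$ with $w(r)>0$ exactly when $r>1/2$. Fix also a bump function $\kappa$ supported in $\mathbb D_{1/8}$, with $\kappa(0)>0$. The *core* of a graph is the support of $\kappa\circ\pi_b\circ u$ in it.

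Choose finitely many boxes. Give each box $b$ its own set of $N_b$ labels, where $N_b$ is at least the bound in Lemma 3.2(1). A *perturbation* $A$ assigns to each label $\lambda$ a small, smooth, $J$-antilinear endomorphism $A_\lambda$ of $TX$.

Choose $r_0\in(1/4,1/2]$. A *labelling* of $u$ assigns distinct labels to the sheets of radius greater than $r_0$ in each box. If there are $n_b$ such sheets in $b$, its *mass* is
$$\operatorname{mass}(u)=\prod_b\frac{(N_b-n_b)!}{N_b!}.$$
This is its probability under the uniform distribution on labellings.

A *constraint* is a smooth map $f\colon Y\to(X\setminus L)^k$ from a closed oriented manifold of dimension $4k-\mu(\beta)$. When $T=[0,1]$, it is a cobordism mapping to $T\times(X\setminus L)^k$.

**Definition 3.3.** A *solution* is a labelled immersion $u\colon(\Sigma,\partial\Sigma)\to(X,L)$ in class $\beta$ that satisfies
$$\bar\partial_Ju=A_u\,\partial_Ju,\qquad A_u=\sum_S w(r_S)\,\kappa(\pi_b\circ u)\,1_S\,A_{\lambda(S)}(u),\tag{3.1}$$
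together with points $p_1,\dots,p_k\in\Sigma$ and a point of $Y$ at which $f$ equals $(u(p_1),\dots,u(p_k))$. The sum is over labelled sheets. The $p_i$ may coincide, and solutions are taken up to reparametrisation.

Equation (3.1) says that $du$ is complex-linear for $(1+A_u)J(1+A_u)^{-1}$, which is tame when $A$ is small. Freeze the *weights* $w(r_S)$ and linearise to obtain a real Cauchy–Riemann operator $D_u$. The full linearisation differs from the deformation complex of $D_u$ by a finite-rank term and by finite-dimensional factors for $T$, $Y$ and the $p_i$. So it is oriented by Section 2.3. When $T$ is a point, we will show that the sum
$$\sum_{\text{solutions}}\operatorname{sign}(u)\operatorname{mass}(u)\,[u]\ \in\ \mathrm{Sk}^+(X,L)/\mathcal F^m\tag{3.2}$$
is finite for generic data. It does not depend on $r_0$, because sheets of radius at most $1/2$ have weight zero, and uniform labellings restrict to uniform labellings.

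### 3.3. Compactness

Stable maps may have interior, hyperbolic and elliptic nodes; an elliptic node is a collapsed boundary circle. A *perturbed stable map* is a stable map carrying labelled graphs of radius $1/4$ and size at most 1, with arbitrary weights in $[0,1]$, that satisfies (3.1) with these weights. The graphs contain no nodes, and those in one box are disjoint and have distinct labels. Every solution gives a perturbed stable map.

**Lemma 3.4.** *A sequence of perturbed stable maps, for converging data, has a subsequence that Gromov converges to a perturbed stable map. The convergence is smooth away from nodes. Graphs of bounded size and radius converge to graphs that contain no nodes.*

*Proof.* There is $\delta>0$ with the following property. A connected subset of the domain, whose image has diameter less than $\delta$, lies in every graph whose core it meets. On such a subset, the map is therefore holomorphic for one member of a compact family of tame structures on $X$. By monotonicity, nonconstant components have area bounded below. So only finitely many topological types occur.

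The functions $g$ are bounded in $C^{1,\alpha}$ and satisfy an elliptic system. After passing to a subsequence, they converge smoothly on compact sets, as do the weights and the transition maps between overlapping graphs.

Now remove a smoothly bounded neighbourhood of the cores, lying compactly within the union of the graphs. The remaining curves are $J$-holomorphic, and converge smoothly near their new boundary. Gromov compactness holds for curves of bounded area and topology with free and totally real boundary, provided the complex structures do not degenerate at the free boundary [IS, Theorem 1.1 and §5]. Apply it, and put back the removed part. ∎

**Lemma 3.5.** *There is a finite set of boxes, and a convex $C^\infty$ neighbourhood of the zero perturbation, with the following property. If solutions converge to a perturbed stable map whose perturbation lies in this neighbourhood, then every nonconstant component of the limit contains a limit of sheets of radius at least $3/4$. The same holds for any larger set of boxes.*

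*Proof.* Let $u$ be a $J$-holomorphic stable map. Each nonconstant component has an immersed point, not a node, outside $\bar U$. Choose a box in which a disc around this point is the graph of $g=0$ over $\mathbb D_2$.

A nonconstant component of a nearby map has area bounded below, so it cannot lie close to the nodes and constant components of $u$. It therefore contains a graph of radius 1 and size less than $1/4$, whose closure is free of nodes. By compactness, finitely many boxes suffice for all $u$.

By Lemma 3.4, every perturbed stable map has such graphs once $A$ is small enough. Solutions converging to it converge smoothly near these graphs, so Lemma 3.2(2) gives the required sheets. ∎

From now on, the boxes and $A$ are chosen as in this lemma.

## 4. Limits of solutions

In this section, we show that generic limits are worldsheets or have one boundary node.

Let solutions $u_n$ converge as in Lemma 3.4. Write $v$ for the normalisation of the nonconstant components of the limit. A *cluster* is a connected component of the union of the nodes and constant components. It meets the domain of $v$ in a nonempty finite set of *attaching points*. Write $W_n$ for the connected part of the domain of $u_n$ that converges to a small neighbourhood of a given cluster. For large $n$, it misses all cores.

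### 4.1. Ghost components

**Lemma 4.1.**

1. *If a cluster maps into $X\setminus L$ and has only one attaching point, then $dv$ vanishes there.*
2. *If $v$ is a worldsheet, there are no clusters. If $v$ is a wall curve, the only possible cluster is the corresponding boundary node.*

*Proof.* Suppose in (1) that $dv\neq0$. The curves $u_n(W_n)$ are holomorphic, so have bounded mean curvature. They converge as varifolds to an embedded disc of multiplicity one. By Allard's theorem [Al], for large $n$ they are embedded discs of multiplicity one near the limit point. A holomorphic map of degree one onto a disc is an isomorphism, so $W_n$ is a disc. The cluster then has genus zero and one attaching point, contrary to stability.

In (2), all clusters map to $L$ by (1). Double $W_n$ if it meets the boundary. The result converges to one smooth branch, or to two branches with independent tangents. Choose holomorphic coordinates $(z_1,z_2,z_3)$ in which these branches are the first one or two axes.

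With one branch, $z_1$ has degree one over a small disc. So the doubled $W_n$ is a disc, which again contradicts stability.

With two branches, $z_1+z_2$ has degree two over a small disc. Let $P,P'$ be the preimages of a point $c$. The holomorphic function $(z_1(P)-z_1(P'))^2$ is close to $c^2$ on a small circle, so it has two zeros. It vanishes at every branch value. The doubled $W_n$ therefore has $\chi\ge0$, and is an annulus. By stability, the cluster is a single node. ∎

### 4.2. Transversality

A *model problem* is equation (3.1) for maps $v$ from a fixed smooth surface, with varying complex structure and distinct marked points, subject to three conventions.

- The sum is over a fixed set of distinctly labelled graphs of radius $1/4$, each of which extends to a larger radius.
- Every component contains at least one of these graphs.
- The weights are given positive functions of $v$ and the marked points, with the differentiability of Lemma 3.2(3).

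Since $X$ has dimension 6, its index is $\mu(\beta)+\dim T$ for every topological type, plus 2 for each interior marked point and 1 for each boundary marked point.

The *jet* of $v$ at a marked point is its value together with its derivative in one direction. At a boundary point, we use the direction along the boundary.

**Lemma 4.2.** *Fix a model problem and a submanifold of the space of jets at its marked points. For generic $A$, the solutions with jets in this submanifold are transversely cut out.*

*Proof.* We show that the linearisation of the equation and the jet map is onto when $A$ is allowed to vary. The Sard–Smale theorem then applies as in [MS, Chapter 3], using a Banach space of smooth perturbations that is dense in $C^\infty$.

Choose an open set $O$ that meets every component, lies where $\kappa>0$ in the graphs, and has no marked point in its closure. Let a smooth $(0,1)$-form $\alpha$ and jets at the marked points be given. Choose a section $\xi_0$ with these jets that solves $D_v\xi_0=\alpha$ near the marked points.

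Sections vanishing to second order at the marked points are sections of a twisted bundle pair. On this pair, $D_v$ induces a Cauchy–Riemann operator with bounded coefficients. By unique continuation, its cokernel is spanned by smooth forms supported in $O$. So we can correct $\xi_0$ to a section $\xi$ with the same jets, such that $D_v\xi-\alpha$ is supported in $O$. By elliptic regularity, $\xi$ is smooth.

The map $v$ embeds each graph, and each label is used only once. So a variation of the $A_\lambda$ cancels this error. The variation $\xi$ also changes each weight $w$ by some $\delta w$, and this is cancelled by the further variation $\delta A_\lambda=-(\delta w/w)A_\lambda$.

The image of the linearisation is therefore dense. It is also closed, because $D_v$ is Fredholm. ∎

When $T=[0,1]$, we vary the data only over the interior of $T$.

### 4.3. Generic limits

**Proposition 4.3.** *For generic $A$ and $f$, the normalised limit $v$ is a transversely cut out solution. It is a worldsheet or, when $T=[0,1]$, a wall curve at which the solutions cross the wall transversely. Either $u_n\to v$ smoothly, or $v$ is a wall curve and $u_n$ converges to the corresponding curve with a boundary node.*

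*Proof.* We first show that $v$ solves one of countably many model problems, and then count dimensions.

Consider a limit $S$ of labelled sheets, with radius $r>1/2$. Suppose that its closure contains no attaching point and no critical point of $v$. Then the convergence is smooth near the closure, and $S$ is a sheet of $v$. Its weight is the usual function of $v$.

Otherwise, the closure contains such a point $p$. Since $S$ is a graph without nodes, $p$ lies on its boundary. Hence
$$r=|\pi_b(v(p))|.\tag{4.1}$$
By Lemma 4.1(1), $v$ has a critical point or a double point over $v(p)$. For each point $v(p)$ arising in this way, mark one critical point or one pair of preimages. By (4.1), the weight of $S$ is a smooth function of $v$ and these marked points.

By Lemma 3.5, every component carries a positive weight. So $v$ solves a model problem, from a countable list. It also meets the constraint, since a limit of $p_i$ that lies in a cluster can be replaced by an attaching point.

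Choose $A$ so that Lemma 4.2 holds for all these problems and all the conditions in the table below. Then choose $f$ transverse to the resulting evaluation maps. Without further conditions, the constrained solutions have dimension $\dim T\le1$.

| Condition on $v$ | Change in dimension |
|---|---|
| interior critical point | $-4$ |
| boundary critical point | $-2$ |
| two interior points with the same image | $-2$ |
| an interior and a boundary point with the same image | $-3$ |
| two boundary points with the same image | $-1$, or $-3$ with dependent tangents |
| three boundary points with the same image | $-3$ |
| an interior point on $L$ | $-1$, or $-3$ if the tangent plane meets $TL$ |

These changes add for conditions at disjoint sets of points. So no critical point or double point occurs off $L$, and (4.1) never arises. At most one condition of codimension one occurs, and only when $T=[0,1]$. Thus $v$ is a worldsheet or a wall curve.

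Lemma 4.1(2) now describes the convergence. It is smooth away from $L$, so the sheets of $v$ with positive weight are exactly the limits considered above, and $v$ is a solution. Its linearisation is that of the model problem, because $w$ and $w'$ vanish for $r\le1/2$. ∎

This proof uses only the equation satisfied by the limit. So it also applies when the $u_n$ are solutions for data converging to the given data. This includes data with extra boxes whose perturbations tend to zero.

When $T$ is a point, call the data *regular* if every sequence of this more general kind has a subsequence converging smoothly to a transversely cut out solution that is a worldsheet. Generic data are regular. For regular data, (3.2) is a finite sum. By the implicit function theorem, it is unchanged by small changes of the data. It is also unchanged by adding boxes with sufficiently small perturbations, since the masses of the extra labellings sum to 1.

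## 5. Invariance

In this section, we prove Theorem 1.1 by matching the ends of a one-parameter family of solutions with the relations (2.1).

### 5.1. Smoothing a boundary node

**Lemma 5.1.** *Let $v$ be a wall solution in a generic family, with $\chi(v)-1>-m$. For each labelling, the solutions near the corresponding nodal curve form a single arc, parametrised by small $\epsilon>0$. They are worldsheets.*

*Proof.* Because $J$ is integrable near $L$, we can use Laurent series, as in [RRS]. Choose holomorphic coordinates near the node in which $L=\mathbb R^3$. The doubled domain has two branches there, with coordinates $x$ and $y$ in discs of radius 3. The involution is $(x,y)\mapsto(\bar x,\bar y)$ in the hyperbolic case and $(\bar y,\bar x)$ in the elliptic case. The smoothing $\Sigma_\epsilon$ is given by $xy=\epsilon$.

Consider maps $\phi$ of the nodal domain whose doubles are holomorphic on $|x|<1$ and $|y|<1$. Write $\phi_1,\phi_2$ for the two branches, and $\phi_0$ for the value at the node. Let $\gamma$ be a cutoff function of $|x|$ that equals 1 for $|x|\le1$ and 0 for $|x|\ge2$. Define a map of $\Sigma_\epsilon$ by
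$$\phi^\epsilon=\phi_1(x)+\gamma(x)\big(\phi_2(\epsilon/x)-\phi_0\big)\qquad\text{where }|x|\ge|y|,$$
and by the symmetric formula where $|y|\ge|x|$.

By Laurent expansion, $\phi\mapsto\phi^\epsilon$ is a bijection onto the nearby maps that are holomorphic on the neck. The form
$$\bar\partial\phi^\epsilon=\bar\partial\phi_1+(\bar\partial\gamma)\big(\phi_2(\epsilon/x)-\phi_0\big)$$
is supported in $|x|\ge1$ and depends smoothly on $(\epsilon,\phi)$, including at $\epsilon=0$. All sheets lie outside this region. So (3.1) and the constraint form a differentiable Fredholm equation on a fixed Banach manifold, with parameter $\epsilon$.

At $\epsilon=0$, this is the equation for a wall solution, whose linearisation is invertible. The implicit function theorem gives exactly one solution for each small $\epsilon$. Any sequence converging to the nodal curve is eventually of this form.

The two tangents at the node are independent over $\mathbb C$. So $(x,y)\mapsto\phi_1(x)+\phi_2(y)-\phi_0$ is an embedding near the origin. The doubled curve is therefore embedded there, and meets $L$ only in its real points. Away from the node, being a worldsheet is an open condition. ∎

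### 5.2. The cobordism argument

**Proposition 5.2.** *Let a family of data over $[0,1]$ be regular at its ends and generic in between. Then the two counts (3.2) agree in $\mathrm{Sk}(X,L)/\mathcal F^m$. If $[\omega_t]\in H^2(X,L;\mathbb R)$ is constant, they agree in $\mathrm{Sk}^+(X,L)/\mathcal F^m$.*

*Proof.* We cut the space of solutions into arcs, and show that their ends over the interior of $T$ cancel.

Through each solution passes an arc of solutions, which depends only on the labels of the sheets of radius at least $1/2$. Countably many such arcs cover all solutions. Choose $r_0\in(1/4,1/2)$ to be a regular value of every radius function on these arcs. Choose it also to differ from all radii that occur at walls or at $t=0,1$.

By Lemmas 3.4 and 5.1 and Proposition 4.3, only finitely many solutions lie on a wall or have a sheet of radius $r_0$. Removing them leaves finitely many oriented arcs and circles. The mass and the isotopy class are constant on each. So the sum of $\operatorname{mass}(u)[u]$ over the oriented ends of the arcs is zero. The ends at $t=0,1$ contribute the difference of the two counts.

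Consider a solution with sheets of radius $r_0$, and fix the labels of its larger sheets. The remaining labels do not affect the equation nearby. On either side of this solution, every extension of the fixed labels occurs, and the masses of these extensions have the same sum. So these ends cancel.

The remaining ends come from the wall solutions $v$. Each has two chamber ends, with opposite signs $\varepsilon_+=-\varepsilon_-$. If $\chi(v)-1>-m$, it also has one nodal end, with sign $\varepsilon_{\mathrm{sm}}$. Every nodal end arises in this way. These ends have the same mass, because their sheets lie away from $L$.

Theorem 2.2 compares the signs. Indeed, the finite-rank term in the linearisation can be homotoped to zero, and the factors for $T$, $Y$ and the $p_i$ are the same in the chamber and smoothing problems. So $\varepsilon_{\mathrm{sm}}=\varepsilon_-$ at elliptic and connected hyperbolic walls, and $\varepsilon_{\mathrm{sm}}=\varepsilon_+$ at disconnected hyperbolic walls. By (2.1),
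$$\varepsilon_+[v_+]+\varepsilon_-[v_-]+\varepsilon_{\mathrm{sm}}[u]=0.$$
If $\chi(v)-1\le-m$, there is no nodal end, but then $[u]\in\mathcal F^m$.

Finally, every component of every solution has positive area. So when $[\omega_t]$ is constant, we have used only relations of $\mathrm{Sk}^+$. ∎

### 5.3. Proof of Theorem 1.1

Fix $J$ and the boxes. Any two regular choices of $(A,f)$ with bordant constraints are joined by a generic family, so they have the same count. In particular, we may take $A$ as small as we like.

Given two sets of boxes, form their disjoint union. Adding the second set with a tiny perturbation does not change the count made with the first, and the same holds with the two sets exchanged. So the count is independent of the boxes and the label sets.

Given two choices of $(\omega,J)$, Lemma 2.1 joins them by a path. Lemma 3.5 provides boxes for the whole path, and Proposition 5.2 applies. Data that are regular for $m+1$ are regular for $m$, so the counts define an element of the completion.

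We now have an additive function on the oriented bordism group of $(X\setminus L)^k$. Rationally, bordism surjects onto homology. The kernel is spanned by maps $Y'\times P\to Y'\to(X\setminus L)^k$ with $\dim P>0$ [CF]. For a generic map of $Y'$, the dimension count in Proposition 4.3 shows that no limit meets it. So the count vanishes on the kernel. ∎

**Example 5.3.** Suppose that, for every $J$-holomorphic stable map meeting the constraint, the normalised nonconstant part is a transversely cut out worldsheet. By Lemma 4.1, $A=0$ is then regular, and $Z_\beta$ is the naive signed count.

For instance, take $\mathbb{RP}^3\subset\mathbb{CP}^3$, the class of a complex line, and two generic point constraints $P$ and $Q$. The double of a curve meeting them has degree 2 and contains the non-coplanar points $P,\bar P,Q,\bar Q$. So it is a pair of skew lines. Hence
$$Z_\beta=\pm[\text{the line }PQ]\pm[\text{two discs, one through }P\text{ and one through }Q].$$
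This is nonzero. In this class, every generator of $\mathrm{Sk}^+$ has $\chi\le2$, so the relations preserve the coefficient of spheres.

## 6. Relative invariants

In this section, we extend the construction to curves with prescribed contact along a divisor $V$. We treat limits of curves in a degenerating symplectic sum at the same time.

### 6.1. Geometric setup

Identify a neighbourhood of $V$ with the unit disc bundle of its Hermitian normal bundle $N$. We now require $J$ to be *standard* there, meaning that it is determined by a tame structure $J_V$ on $V$ and a unitary connection. A map $(u_V,\zeta)$ into this neighbourhood is holomorphic when $u_V$ is holomorphic and $\zeta$ is a holomorphic section of $u_V^*N$. After an isotopy, any two such choices are joined by a path.

A symplectic sum is a fibre $X_s$ of a symplectic 8-manifold $\mathcal X$ over a disc, with central fibre $X_0=X_1\cup_VX_2$ [IP, §2]. Near $V$, the total space is $\{|\zeta_1|,|\zeta_2|<1\}\subset N\oplus N^*$, and $s=\zeta_1\zeta_2$. Give $\mathcal X$ a tame almost complex structure that preserves the fibres, is standard near $V$, and is an adapted product near $L$. We take $s\ge0$. Write $\zeta$ for $\zeta_1$ on $X_s$ and $X_1$, and for $1/\zeta_2$ on $X_2$.

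**Definition 6.1.** A *relative solution* of type $\eta$ is a solution $u$ with no component in $V$, together with *contact points* $c_1,\dots,c_\ell$ such that $u^*V=\sum_j\eta_jc_j$. The contact points may coincide. The constraint now maps to $(X\setminus(L\cup V))^k\times V^\ell$, and also constrains the points $u(c_j)$.

Near the contact points, write $\zeta=\prod_j(x-c_j)^{\eta_j}e^h$ in a holomorphic coordinate $x$. Then $(u_V,h)$ satisfies a smooth Cauchy–Riemann equation that does not involve the $c_j$. So the problem is smooth even where contact points coincide. Its linearisation uses the bundle $u^*TX(-\log V)$, and is oriented by Section 2.3. Before constraints, its index is $\mu_{\log}+2\ell$, where $\mu_{\log}=\mu(\beta)-2V\cdot\beta$.

### 6.2. Boxes along the divisor

Ordinary boxes are now chosen away from $V$. To perturb components that fall into $V$, we need a second kind.

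A *box along $V$* is an open embedding $b\colon\mathbb R^2\times\mathbb R^2\to V$, with a unitary trivialisation of $N$ over its image. A graph in this box is a disc on which $u_V$ parametrises the graph of a function $g$ over $\mathbb D_r$, and $\zeta=\zeta(0)e^h$ is nowhere zero, with $h(0)=0$. Its size is
$$e=\|(g,h)\|^2_{H^3(\mathbb D_r)}+K\,d^2.$$
Here $d$ is the distance from the centre of the graph to $V$. The constant $K$ is large enough that sheets stay well inside the neighbourhood of $V$.

A perturbation in such a box is an antilinear map $TV\to TV\oplus\mathbb C$. We regard it as an endomorphism that kills the fibre direction and is invariant under rescaling $\zeta$. It alters only $J_V$ and the connection form, so it is smooth on $\mathcal X$.

Sections 3–5 used three properties of boxes: $r+e$ increases with $r$, sheets have bounded geometry, and a perturbation can produce any $(0,1)$-form on a core. These properties hold for boxes along $V$. So, for $s>0$, we may use them on $X_s$ without changing the invariant. Lemma 3.4 also holds in $X$ and in $\mathcal X$, if we record only $g$ for a graph whose limit lies in $V$.

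**Lemma 6.2.** *Consider solutions on discs that are free of contact points and converge smoothly to a disc in $V$. Once $A$ is small enough, the first four derivatives of $\log\zeta$ are bounded on smaller discs, in terms of $E$ and the limiting disc. Consequently:*

1. *Lemma 3.5 holds for relative solutions, and for solutions in $X_s$ with $s$ small, using boxes of both kinds.*
2. *On each limit component in $V$, a subsequence of rescalings of $\zeta$ converges to a meromorphic section. Its zeros and poles lie at nodes and at limits of contact points.*

*Proof.* We use Hofer's energy argument [Ho]. Put $H=\log|\zeta|$. The equation expresses $dd^cH$ as the pullback of a bounded 2-form on $V$, up to an error from the ordinary boxes that is small with $A$. So the total mass of $dd^cH$ is bounded in terms of $E$.

By Stokes' theorem, the fluxes of $\nabla H$ through any two level sets differ by a bounded amount. Near the boundary of the neighbourhood of $V$, the average flux is bounded by the area. So
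$$\int_{c\le H\le c+1}|\nabla H|^2$$
is bounded independently of $c$.

If $\nabla H$ were unbounded on the smaller discs, rescaling would give a nonconstant harmonic function on $\mathbb C$ with bounded gradient. Such a function is linear, and violates the integral bound. So $\nabla H$ is bounded, and elliptic regularity bounds the higher derivatives.

For (1), consider a nonconstant component in $V$ of an unperturbed stable map. Choose disjoint embedded closed discs in it, free of nodes, and more numerous than the contact points. Flatten each disc by a box along $V$, and zoom in until the bound just proved makes $h$ small in $H^3(\mathbb D_1)$. Every nearby solution then has a graph of radius 1 and size less than $1/4$ in one of these boxes. The rest of the proof of Lemma 3.5 is unchanged.

For (2), the bounds give a nowhere zero holomorphic limit away from the listed points. It satisfies the same integral bound, so it has no essential singularity. ∎

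### 6.3. Limits near the divisor

We need to understand limits in three situations.

- **(R)** Relative solutions, with a generic constraint and $\dim T\le1$.
- **(M)** Relative solutions in $X_1\sqcup X_2$, of type $\eta$ on each side. The constraint is the product of the diagonal in $V^\ell\times V^\ell$ with a generic constraint $f$ away from $V$.
- **(G)** Solutions in $X_s$ with constraint $f$, as $s\to0$.

In (M), the two copies of a box along $V$ share their labels and perturbations, just as they do in a limit of type (G). Each label is still used only once, so Lemma 4.2 is unaffected. A *matched pair* is a solution of (M) whose contact points on each side are distinct.

**Proposition 6.3.** *For generic data, the normalised limit $v$ has no component in $V$, and the conclusions of Proposition 4.3 hold away from $V$. The projection $v_V$ is immersed at each contact point, and distinct contact points on the same side have distinct images. Moreover:*

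- *In* (R)*, the $c_j$ stay distinct, and the convergence is smooth near $V$.*
- *In* (M)*, the maps converge smoothly, and $v$ is a matched pair whose type is obtained by merging entries of $\eta$.*
- *In* (G)*, $v$ is a matched pair, and each pair of contact points is the limit of an annulus.*

*In* (M) *and* (G)*, the matched pair is transversely cut out, and the two branches of $v_V$ at each contact point are transverse.*

*Proof.* We extend the dimension count of Proposition 4.3 to clusters in $V$.

Include the limits of the $c_j$ in the definition of a cluster. By Hurwitz's theorem, a component not contained in $V$ meets $V$ only at attaching points. In (M), merge clusters on the two sides that contain corresponding contact points.

Let a cluster in $V$ have $n$ attaching points. In (R), let $i$ be the number of $c_j$ that it contains; in (M) and (G), put $i=0$. By Lemma 6.2, $\zeta$ has an order at each attaching point. The argument principle on the approximating curves shows that these orders sum to $\sum\eta_j$, over the $c_j$ in the cluster, in (R). They sum to zero in (M) and (G).

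Mark all these attaching points, and give each component in $V$ its section $\zeta$. A limit of sheets is either a sheet, or has its radius given by (4.1) at an attaching point or a critical point. On a component in $V$, we mark any such critical point that is not already marked. It is a critical point of $v_V$, so this lowers the dimension by 2. Off $V$, we proceed as before. Thus $v$ solves a model problem for the logarithmic tangent bundle, to which Lemma 4.2 applies. The logarithmic Maslov indices of its components sum to that of the original problem.

The $n$ attaching points of a cluster contribute $2n$ to the dimension, and their coincidence in $V$ contributes $-4(n-1)$. Compared with the original problem, the cluster therefore changes the dimension by
$$4-2n-2i.$$
This is positive only when $n=1$ and $i=0$. In that case, the projections of the $W_n$ are $J_V$-holomorphic, so the proof of Lemma 4.1(1) shows that $dv_V$ vanishes at the attaching point. This lowers the dimension by a further 4.

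So every cluster contributes an even, nonpositive number, and the constrained model problem has dimension at most $\dim T\le1$. If a component lay in $V$, rescaling its section $\zeta$ would give a 2-dimensional family of solutions. Hence no component lies in $V$, and $n+i=2$ for every cluster in $V$.

In (R), all orders are now positive, so $n=i=1$. In (M) and (G), each cluster has one attaching point on each side, with equal contact orders.

The remaining statements about jets follow from Lemma 4.2. A critical point of $v_V$ at a contact point, or a further coincidence of contact points, has codimension 4. A tangency of two branches of $v_V$ has codimension 2.

In (R) and (M), the proof of Lemma 4.1(1), applied in $V$, now shows that each connected piece of the approximating curves near a contact point is a disc. So the maps converge smoothly there.

In (G), such a piece $W$ projects to a $J_V$-holomorphic curve in a 4-ball, close to two transverse discs. By the local adjunction formula [Mc], $\chi(W)-2\delta$ depends only on the boundary link, where $\delta\ge0$ counts singularities. For two transverse discs, its value is 0. So $\chi(W)\ge0$, and $W$ is an annulus. ∎

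*Proof of Theorem 1.2(1).* By case (R), no new ends occur in a generic one-parameter family, and the curves are worldsheets or wall curves in $X$. So the arguments of Section 5 apply. We use Theorem 2.2 for the bundle $u^*TX(-\log V)$, with the contact points as interior marked points. ∎

## 7. The gluing formula

In this section, we compute the invariant of $X_s$ in terms of matched pairs, and then express matched pairs in terms of relative invariants.

By linearity, we may assume that $\alpha_1\times\alpha_2$ is represented by a constraint $f$. Choose the data so that Proposition 6.3 holds, and so that they are regular on $X_s$ for a sequence $s\to0$. All classes over $\beta_0$ have the same area and Maslov index.

Let $M(\eta)$ be the sum of $\operatorname{sign}\cdot\operatorname{mass}\cdot\rho_C$ over matched pairs of type $\eta$ and total class $\beta_0$, with $\chi>-m$. Let $P(\eta)$ be the same sum over all solutions of (M). Both are symmetric in the entries of $\eta$. All identities below are modulo $z^m\Lambda$.

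### 7.1. Gluing matched pairs

We use the standard gluing theorem for symplectic sums [LR, IP, P3], in the following form.

> Let $J_w$ be a finite-dimensional family of almost complex structures on $\mathcal X$, standard near $V$. Suppose that the space of matched $J_w$-holomorphic pairs, with $w$ varying, is transversely cut out at a pair of type $\eta$ with distinct contact points. For small $s$, the nearby curves in $X_s$ with annular necks form $\eta_1\cdots\eta_\ell$ transversely cut out copies of a neighbourhood in this space. The identifications converge to the identity away from the contact points as $s\to0$.

The references treat closed curves. The gluing takes place on the necks, and uses only surjectivity of the linearised operator on the rest of the curve, so a boundary on $L$ makes no difference.

**Lemma 7.1.** *We have*
$$\sum_{\beta\mapsto\beta_0}\rho_CZ_\beta(\alpha_1\times\alpha_2)=\sum_{\ell,\eta}\frac1{\ell!}\prod_j(-\eta_jz^2)\,M(\eta).$$

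*Proof.* By Proposition 6.3, there are finitely many matched pairs. For small $s$, every solution in $X_s$ is close to one of them and has annular necks.

A matched pair is embedded away from its contact points, and the closures of its sheets miss $V$. So, near the pair, equation (3.1) with arbitrary weights $w$ is the holomorphic curve equation for a family $J_w$ of almost complex structures on $\mathcal X$, standard near $V$.

The gluing theorem gives $\prod\eta_j$ copies of the space of pairs with free weights. These copies have the same orientation as that space, by the compatibility with interior nodes in Section 2.3. On each copy, the solutions are the zeros of the difference between the free weights and the weights $w(r_S)$. As $s\to0$, this function converges uniformly to one with a single nondegenerate zero. So the signed number of solutions on each copy is the sign of the pair.

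Gluing preserves the mass, the boundary link and the intersection with $C$, and lowers $\chi$ by $2\ell$. By (2.2), it multiplies $\rho_C$ by $(-z^2)^\ell$. The factor $1/\ell!$ forgets the ordering of the contact points. ∎

### 7.2. Colliding contact points

For a partition $\Pi$ of the set $\{1,\dots,\ell\}$, let $\eta_\Pi$ be obtained by summing the entries of $\eta$ in each block.

**Lemma 7.2.** *We have*
$$\sum_{\beta_1+\beta_2=\beta_0}\Big(\rho_{C_1}Z^{X_1/V}_{\beta_1,\eta}\otimes\rho_{C_2}Z^{X_2/V}_{\beta_2,\eta}\Big)(\alpha_1\times\Delta_\ell\times\alpha_2)=P(\eta)=\sum_\Pi M(\eta_\Pi).$$

*Proof.* By Proposition 6.3, a solution of (M) consists of a partition $\Pi$ and a matched pair of type $\eta_\Pi$. We show that it is transversely cut out, with the same sign as the pair.

Restrict the linearisation to variations that move the contact points in each block together. It then takes values in the subspace where the matching conditions within each block agree, and it is the linearisation for the pair.

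For a block of $n$ points, the induced map on the quotients is
$$(\mathbb C^n/\mathbb C)\oplus(\mathbb C^n/\mathbb C)\longrightarrow(\mathbb C^n/\mathbb C)\otimes TV,\qquad(\delta c,\delta c')\longmapsto\delta c\otimes\tau-\delta c'\otimes\tau'.$$
Here $\tau$ and $\tau'$ are the tangent vectors to the two branches of $v_V$. They are independent, so this is a complex-linear isomorphism. This proves the claim about signs, and hence the second equality.

It also shows that the data for (M) are regular. So $P(\eta)$ is the relative invariant of $X_1\sqcup X_2$, evaluated on $\alpha_1\times\Delta_\ell\times\alpha_2$. By Theorem 1.2(1), we may compute this invariant using separate boxes on the two sides, and a sum of products of cycles. Solutions are then pairs of solutions, whose signs, masses and values under $\rho_C$ multiply. This gives the first equality. ∎

### 7.3. Proof of Theorem 1.2(2)

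Put
$$\gamma_n=-\frac{(q^{n/2}-q^{-n/2})^2}{n}=-\frac{q^n-2+q^{-n}}{n}.$$
By Lemma 7.2 and the exponential formula, the right-hand side of the theorem is
$$\sum_{\ell,\eta}\frac1{\ell!}\prod_j\gamma_{\eta_j}\,P(\eta)=\sum_{\ell,\eta}\frac1{\ell!}\prod_jd_{\eta_j}\,M(\eta),\qquad\text{where}\quad1+\sum_{n\ge1}d_nx^n=\exp\sum_{n\ge1}\gamma_nx^n .$$
Since $z^2=q-2+q^{-1}$,
$$\exp\sum_{n\ge1}\gamma_nx^n=\frac{(1-qx)(1-q^{-1}x)}{(1-x)^2}=1-\frac{z^2x}{(1-x)^2}.$$
So $d_n=-nz^2$, and Lemma 7.1 identifies this sum with the left-hand side. As $m$ is arbitrary, the formula holds in the completed skein module. ∎

## References

[Al] W. Allard, On the first variation of a varifold, *Ann. of Math.* 95 (1972).

[CF] P. Conner and E. Floyd, *Differentiable periodic maps*, Springer, 1964.

[CM] K. Cieliebak and K. Mohnke, Symplectic hypersurfaces and transversality in Gromov–Witten theory, *J. Symplectic Geom.* 5 (2007).

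[DIW] A. Doan, E.-N. Ionel and T. Walpuski, The Gopakumar–Vafa finiteness conjecture, arXiv:2103.08221.

[DW] A. Doan and T. Walpuski, Counting embedded curves in symplectic 6-manifolds, *Comment. Math. Helv.* 98 (2023).

[ELN] T. Ekholm, P. Longhi and L. Nakamura, The worldsheet skein D-module and basic curves on Lagrangian fillings of the Hopf link conormal, arXiv:2407.09836.

[ES1] T. Ekholm and V. Shende, Skeins on branes, arXiv:1901.08027.

[ES2] T. Ekholm and V. Shende, Ghost bubble censorship, arXiv:2212.05835.

[ES3] T. Ekholm and V. Shende, Counting bare curves, arXiv:2406.00890.

[FO] K. Fukaya and K. Ono, Arnold conjecture and Gromov–Witten invariant, *Topology* 38 (1999).

[Fu] K. Fukaya, Counting pseudo-holomorphic discs in Calabi–Yau 3-fold, *Tohoku Math. J.* 63 (2011).

[Ho] H. Hofer, Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three, *Invent. Math.* 114 (1993).

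[Ia] V. Iacovino, Open Gromov–Witten theory on Calabi–Yau three-folds I, arXiv:0907.5225.

[IP] E.-N. Ionel and T. Parker, The symplectic sum formula for Gromov–Witten invariants, *Ann. of Math.* 159 (2004).

[IS] S. Ivashkovich and V. Shevchishin, Gromov compactness theorem for stable curves, arXiv:math/9903047.

[LR] A.-M. Li and Y. Ruan, Symplectic surgery and Gromov–Witten invariants of Calabi–Yau 3-folds, *Invent. Math.* 145 (2001).

[Mc] D. McDuff, Singularities and positivity of intersections of J-holomorphic curves, in *Holomorphic curves in symplectic geometry*, Birkhäuser, 1994.

[MS] D. McDuff and D. Salamon, *J-holomorphic curves and symplectic topology*, 2nd ed., AMS, 2012.

[P1] B. Parker, Orientations for skein-valued curve counting, arXiv:2610.41233.

[P2] B. Parker, Three dimensional tropical correspondence formula, *Comm. Math. Phys.* 353 (2017).

[P3] B. Parker, Holomorphic curves in exploded manifolds: regularity, *Geom. Topol.* 23 (2019).

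[RRS] J. Robbin, Y. Ruan and D. Salamon, The moduli space of regular stable maps, *Math. Z.* 259 (2008).

[ST] J. Solomon and S. Tukachinsky, Point-like bounding chains in open Gromov–Witten theory, *Geom. Funct. Anal.* 31 (2021).

[SZ] V. Shende and W. Zhang, Welschinger invariants and the Conway polynomial, arXiv:2609.26584.

[We] J.-Y. Welschinger, Open Gromov–Witten invariants in dimension six, *Math. Ann.* 356 (2013).
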